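# Every nontrivial knot has an interval of left-orderable surgeries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $r$-surgery on any nontrivial knot in $S^3$ has left-orderable fundamental group whenever $|r|<1/4$. For fibred knots we obtain the optimal interval $(-1,1)$. For hyperbolic positive braid knots of genus $g$ we obtain all $r<2g-1$. The proof uses actions on ordered sets, and one step resembles Tao Li's method of killing holonomy by cutting and regluing.

## 1. Introduction

Write $K(r)$ for surgery on a knot $K\subset S^3$ with slope $r=p/q\in\mathbb Q$, where $q>0$. Call a 3-manifold *LO* if its fundamental group is nontrivial and left-orderable.

If $K$ is nontrivial and $|r|<1$, then $K(r)$ is irreducible and is not an L-space [OS]. The L-space conjecture [BGW] therefore predicts that it is LO and has a taut foliation. Li and Roberts [LR] constructed taut foliations for an interval of slopes around $0$ on every nontrivial knot. The corresponding statement about orders has remained open, even for fibred knots.

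**Previous results.**

- Culler–Dunfield [CuD], Herald–Zhang [HZ] and Wang [Wa], among others, obtain intervals of LO slopes from $\mathrm{SL}_2(\mathbb R)$ representations. They need additional hypotheses, such as a simple root of the Alexander polynomial on the unit circle.
- Zung [Zu] and Zhao [Zh] obtain large intervals for fibred knots whose monodromy has orientable invariant foliations.
- For arbitrary nontrivial knots, Boyer–Gordon–Hu [BGH2] treat the slopes with $|p|\le2$, with a few exceptions.
- Taut foliations transverse to the surgery core have vanishing Euler class only for a nowhere dense set of slopes [Hu]. Lifting their universal circle actions therefore cannot give an interval.

**New results.**

**Theorem A.** *Let $K$ be any nontrivial knot. Then $K(r)$ is LO whenever $|r|<1/4$ or $1/4<|r|<1/3$.*

The slopes $\pm1/4$ and $\pm1/3$ are covered by [BGH2], so together the two results give $[-1/3,1/3]$. Our proof does not use the Gabai–Mosher existence theorem for pseudo-Anosov flows.

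**Theorem B.** *If $K$ is nontrivial and fibred, then $K(r)$ is LO whenever $|r|<1$.*

The two trefoils show that neither endpoint can be included. We do not obtain all of $(-1,1)$ for non-fibred knots.

**Theorem C.** *Let $K$ be a hyperbolic fibred knot of genus $g$ with degeneracy locus $a\mu+\lambda$, where $a>0$.*

1. *$K(r)$ is LO for all $r<a/2$.*
2. *If $a\ge2g$, then $K(r)$ is LO for all $r<2g-1$.*

*The hypotheses of (2) hold for every hyperbolic fibred knot with a positive diagram, and for every hyperbolic knot with a positive lens space surgery.*

For hyperbolic positive braid knots, this is the orderability counterpart of Nie's theorem on taut foliations [Nie2]. Combined with [Nie1, Nie2], it proves the L-space conjecture for all surgeries on hyperbolic $(1,1)$ L-space knots. It also settles the slopes $24<r<27$ on $o9_{19364}$ (where $g=14$, $a=48$), which are left open in [Zh].

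**Method.** In [Li, §4], Li extends a lamination over a disk by cutting the spirals on its boundary and regluing them into circles. This passes a holonomy defect to the next branch. The absence of sink disks ensures that the defect can always be passed on.

Our treatment of the meridian disk of a Dehn filling resembles this. We first reorder a set on which the knot group acts, so that the holonomy of the filling slope consists of disjoint spirals. We then close all these spirals by keeping one turn of each. A tree structure plays the role of the branch direction: it confines each correction to an outward branch.

The reordering extends the flipping of Calegari–Dunfield [CaD] and the recalibration of Boyer–Gordon–Hu [BGH3]. Our new order need not come from a circular order. This removes a coprimality restriction and gives whole intervals of slopes. Our axioms resemble those of [BBF], and §4 draws on the uses of universal circles in [Cal, BGH1].

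**A standard reduction.** If $Y$ is closed, orientable and irreducible, and $\pi_1Y$ acts nontrivially on a linearly ordered set preserving the order, then $Y$ is LO [BRW, Theorem 1.1]. For nontrivial $K$, the manifold $K(r)$ is irreducible if $r\notin\mathbb Z$ [GL] or $r=0$ [Ga]. In particular $K(0)$ is LO, and we assume $r\ne0$ from now on.

## 2. A filling criterion

Let $G$ be a group and $P\cong\mathbb Z^2$ a subgroup. Put $V=G/P$, with base point $o=P$. We call the elements of $V$ *vertices*. A *branch system* consists of the following data and conditions.

**(B1)** A linearly ordered $G$-set $\tilde V$, an order automorphism $\sigma$ commuting with $G$, and an equivariant identification $\tilde V/\langle\sigma\rangle=V$. We require that $\sigma x>x$ for all $x$, and that $\sigma$-orbits are unbounded in both directions.

Thus $V$ is circularly ordered, and each $V\setminus\{v\}$ is linearly ordered. Fix a lift $\tilde o$ of $o$, and define $e:P\to\mathbb Z$ by $\gamma\tilde o=\sigma^{e(\gamma)}\tilde o$.

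**(B2)** A $G$-invariant family of partitions of the sets $V\setminus\{v\}$ into intervals, called the *branches at $v$*. Write $\pi_v(x)$ for the branch containing $x$. For distinct $v,w,x$ we require
$$\pi_v(x)=\pi_v(w)\quad\text{or}\quad\pi_w(x)=\pi_w(v).\tag{T}$$

**(B3)** A homomorphism $t:P\to\mathbb R$ and a nondecreasing function $h:V\setminus\{o\}\to\mathbb R$, constant on branches, with $h(\gamma x)=h(x)+t(\gamma)$ for $\gamma\in P$.

For $v=\gamma o$ put $d_v(x,y)=h(\gamma^{-1}y)-h(\gamma^{-1}x)$. This does not depend on the choice of $\gamma$.

**(B4)** For each $x,y\in V$, we have $|d_v(x,y)|\le1$ for all but finitely many $v$.

**Theorem 2.1.** *Given a branch system, let $\alpha\in P$ be primitive. Suppose that*
$$|t(\alpha)|>2,\qquad \theta:=-e(\alpha)/t(\alpha)\in(0,1),\qquad \tau:=e+\theta t\not\equiv0 .$$
*Then $G/\langle\!\langle\alpha\rangle\!\rangle$ has a nontrivial order-preserving action on a linearly ordered set.*

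### 2.1. The tree

We first replace each vertex by its coset. Let $X=G$, and let $\tilde X$ be the set of pairs $(\tilde v,\gamma)$ with $\tilde v$ a lift of $\gamma P$. Order $\tilde X$ lexicographically, transporting a fixed invariant order on $P$ to each coset. Both $G$ and $\sigma$ preserve this order, which we denote by $<$.

The branches at $v$ now partition $X$. They are the preimages of the original branches, which we call *old*, and the singletons in the coset $v$. Extend $h$ to $P\subset X$ by $h=t$. Then (T) and (B4) also hold for points of $X$. We apply $\pi_v$ to points of $\tilde X$ through the projection to $X$.

For $x,y\in X\sqcup V$, let $(x,y)$ be the set of vertices $v\ne x,y$ that *separate* them, meaning $\pi_v(x)\neq\pi_v(y)$. A *centre* of $x,y,z$ is a vertex separating each pair. The *leg* of $x$ is the set of vertices $v$ with $\pi_v(x)\ne\pi_v(y)=\pi_v(z)$.

**Lemma 2.2.**

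(a) *Say that $v$ precedes $w$ if $\pi_v(w)=\pi_v(y)$ and $\pi_w(v)=\pi_w(x)$. This linearly orders $(x,y)$, and the vertices preceding $w$ form $(x,w)$.*

(b) *Three points have at most one centre. If none of them separates the other two, then $(x,y)$ consists, in order, of the leg of $x$, the centre if there is one, and the leg of $y$.*

*Proof.* (a) Let $v,w\in(x,y)$ be distinct. One of $x,y$, say $x$, is outside $\pi_v(w)$. By (T), $x\in\pi_w(v)$. Hence $y\notin\pi_w(v)$, and so $y\in\pi_v(w)$. Thus $v$ precedes $w$. The same deduction applies to any $v\in(x,w)$. If $u$ precedes $v$ and $v$ precedes $w$, then $v$ separates $u$ from $w$. So $\pi_u(w)=\pi_u(v)=\pi_u(y)$, which gives transitivity.

(b) If $v\neq w$ were both centres, two of the points would lie outside $\pi_v(w)$, and hence both in $\pi_w(v)$. This is impossible. Now let $v$ be in the leg of $x$, and let $w$ precede $v$. Then $y,z\notin\pi_v(w)$, so $y,z\in\pi_w(v)$, and $w$ is also in the leg of $x$. The same holds with $x$ and $y$ exchanged. ∎

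### 2.2. Reordering

The preimage in $\tilde X$ of a branch is a $\sigma$-orbit of disjoint intervals, its *lifts*. Let $\tilde D_v$ be the set of lifted branches at $v$, and let $[x]_v\in\tilde D_v$ be the one containing $x$.

For $B\in\tilde D_o$, let $j(B)$ be the integer $j$ such that $B$ lies over $[\sigma^j\tilde o,\sigma^{j+1}\tilde o)$. Given any $\theta\in(0,1)$, put $H=j+\theta h$ and $\tau=e+\theta t$. Then
$$H(\sigma B)=H(B)+1,\qquad H(\gamma B)=H(B)+\tau(\gamma)\quad(\gamma\in P).$$

A *block* is a level set of the pair $(j,h)$. A linear order $\prec$ on $\tilde D_o$ is *admissible* if it is $P$-invariant, makes $H$ nondecreasing, and agrees with $<$ on each block. We transport it by $G$ to orders $\prec_v$ on all the $\tilde D_v$.

An admissible order agrees with $<$ on lifts $B<B'$ of old branches with $|h(B)-h(B')|\le1$. Indeed, if $j(B)<j(B')$, then $H(B')-H(B)\ge1-\theta>0$. Otherwise $h(B)\le h(B')$, with equality only within a block.

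**Lemma 2.3.** *An admissible order determines a $G$-invariant linear order $\lhd$ on $\tilde X$ and an equivariant family of maps $\rho_w:\tilde X\to\tilde D_w$. The interval $\rho_w(x)$ is a lift of $\pi_w(x)$, and*
$$x\lhd y\iff\rho_w(x)\prec_w\rho_w(y)\qquad\text{whenever }\pi_w(x)\ne\pi_w(y).\tag{1}$$
*If $\sigma$ preserves $\prec$, then it preserves $\lhd$ and commutes with each $\rho_w$.*

*Proof.* Let $B\ne\pi_v(x)$ be a branch at $v$. In the order $\prec_v$, the element $[x]_v$ lies between two consecutive lifts of $B$. In the order $<$, exactly one point of the $\sigma$-orbit of $x$ lies between these two lifts. Call it $u_{v,B}(x)$.

The map $u_{v,B}$ is nondecreasing on this $\sigma$-orbit. It is the identity there if both branches are old and $|d_v(x,B)|\le1$. If $v$ separates $x$ and $y$, the definition gives
$$u_{v,\pi_v(y)}(x)<y\iff[x]_v\prec_v[y]_v\iff x<u_{v,\pi_v(x)}(y).\tag{2}$$

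On each $\sigma$-orbit let $\lhd$ equal $<$. For $x,y$ in different orbits, (B4) shows that only finitely many vertices of $(x,y)$ give a nonidentity map in (2). Let $v_1,\dots,v_k$ be any increasing list in $(x,y)$ containing them. Put $u_i=u_{v_i,\pi_{v_i}(y)}$ and $u_i'=u_{v_i,\pi_{v_i}(x)}$. Define
$$x\lhd y\iff u_i\cdots u_1(x)<u'_{i+1}\cdots u'_k(y).\tag{3}$$
By (2), this condition is independent of $i\in\{0,\dots,k\}$. It is also independent of the list, and exactly one of $x\lhd y$ and $y\lhd x$ holds.

To define $\rho_w(x)$, apply to $x$ the maps $u_{v,\pi_v(w)}$ for $v\in(x,w)$, in order. Only finitely many are not the identity. Then take the lifted branch at $w$ containing the result. Equations (2) and (3), with $w$ included in the list, give (1).

It remains to exclude 3-cycles. If two of the three points share a $\sigma$-orbit, this follows from monotonicity of the $u_i$. Otherwise apply to each of $x,y,z$ the maps along its leg, obtaining $x^*,y^*,z^*$. If there is no centre, (3) says that $\lhd$ orders $x,y,z$ as $<$ orders $x^*,y^*,z^*$. If there is a centre $w$, use (1) at $w$. In neither case is there a cycle.

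The invariance statements follow from the construction. ∎

Now take $\alpha$ and $\theta$ as in Theorem 2.1, so that $\tau(\alpha)=0$. For $v=\gamma o$ put $\alpha_v=\gamma\alpha\gamma^{-1}$.

**Lemma 2.4.** *There is an admissible order in which each $\langle\alpha\rangle$-orbit is an interval.*

*Proof.* Since $t(\alpha)\ne0$, the group $\langle\alpha\rangle$ permutes the blocks freely. Hence $Q=\tilde D_o/\langle\alpha\rangle$ is partitioned into ordered blocks, and $H$ descends to $Q$.

The group $P/\langle\alpha\rangle\cong\mathbb Z$ permutes the level sets of $H$ freely, because $\tau\not\equiv0$. Choose one level set from each orbit, order its blocks arbitrarily, and transport this choice by $P$. Together with $H$, this orders $Q$ invariantly. Finally, order $\tilde D_o$ first by the image in $Q$, and within each orbit by $B\prec\alpha B$. ∎

These orbits are the spirals. For the resulting order $\lhd$, equation (1) gives
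$$x\lhd y\iff\alpha_w^kx\lhd y\qquad\text{for all }k,\text{ provided }\pi_w(y)\notin\langle\alpha_w\rangle\pi_w(x).\tag{4}$$

### 2.3. Closing the spirals: proof of Theorem 2.1

Put $L=|t(\alpha)|$. A *window* at $w$ is a set of branches at $w$ containing exactly one from each $\langle\alpha_w\rangle$-orbit. For $v\ne w$, the set
$$W_w^v=\{B:\ -L/2\le d_w(v,B)<L/2\}$$
is a window. It contains $\pi_w(v)$ and depends only on $\pi_w(v)$. Define
$$E_v=\{x\in\tilde X:\ \pi_w(x)\in W_w^v\text{ for all }w\ne v\},\qquad F_v=E_v/\langle\alpha_v\rangle.$$

A choice of window $W_v^v$ at $v$ identifies $F_v$ with
$$Z_v=\{x\in\tilde X:\ \pi_w(x)\in W_w^v\text{ for all }w\},$$
which is ordered by $\lhd$. The resulting order on $F_v$ does not depend on the choice. Indeed, a change of window moves points in the same branch by the same power of $\alpha_v$, and (4) handles points in different branches. Each $\gamma\in G$ induces an order isomorphism $F_v\to F_{\gamma v}$.

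We will construct an equivariant family of order isomorphisms $\Phi_{v'v}:F_v\to F_{v'}$ with
$$\Phi_{v''v'}\Phi_{v'v}=\Phi_{v''v}.\tag{5}$$

**Step 1: nearby vertices.** Call a finite set $\Omega\subset V$ *small* if $|d_w(v,v')|<L/2$ for all $v,v'\in\Omega$ and all $w\ne v,v'$. Let $\hat\Omega$ consist of $\Omega$ and the vertices separating two of its elements.

A branch is *inner* if it contains an element of $\Omega$. The remaining branches at vertices of $\hat\Omega$ are *outer*. By smallness, $W_w^v$ contains all inner branches at $w$ when $v\in\Omega\setminus\{w\}$. For $v\in\Omega$, the inner branches at $v$ lie in distinct $\langle\alpha_v\rangle$-orbits. Choose $W_v^v$ to contain them.

If $w\in\hat\Omega$ and $u\ne w$, then $\pi_u(w)$ is inner. This is clear for $w\in\Omega$. Otherwise some element of $\Omega$ is outside $\pi_w(u)$, and (T) puts it in $\pi_u(w)$. It follows from (T) that an outer branch at one vertex of $\hat\Omega$ is contained in an inner branch at every other vertex of $\hat\Omega$. In particular, the outer branches are pairwise disjoint.

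Let $v\in\Omega$, and let $x$ lie over an outer branch $B$ at $w$. We claim that
$$x\in Z_v\iff B\in W_w^v\ \text{ and }\ x\in E_w.\tag{6}$$
To see this, consider a vertex $u\ne w$. If $\pi_w(u)=B$, then $\pi_u(v)=\pi_u(w)$, so $W_u^v=W_u^w$. Otherwise $\pi_u(x)=\pi_u(w)$. This branch is inner, and belongs to both $W_u^v$ and $W_u^w$. This proves (6).

If $x$ lies over no outer branch, then the condition $x\in Z_v$ is independent of $v\in\Omega$. This is because $W_w^v$ is independent of $v$ when $w\notin\hat\Omega$.

For $v,v'\in\Omega$, define $\Phi_{v'v}:Z_v\to Z_{v'}$ as follows. Fix the points over no outer branch. Over an outer branch $B\in W_w^v$, apply the unique power of $\alpha_w$ taking $B$ into $W_w^{v'}$.

The image branch is outer, since both windows contain all inner branches. So (6) shows that these maps are bijections, and they satisfy (5) within $\Omega$. They also preserve order. Two points over the same outer branch are moved by the same group element. Any other two points can be moved one at a time using (4).

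The map has a description not involving $\Omega$: it fixes $x$ if $x\in Z_{v'}$, and otherwise corrects $x$ at the unique vertex where a window condition fails. Changing $W_v^v$ or $W_{v'}^{v'}$, while keeping the inner branches, only changes representatives. Thus $\Phi_{v'v}:F_v\to F_{v'}$ depends only on the small pair $\{v,v'\}$, and is equivariant.

**Step 2: arbitrary vertices.** Call $w\in(v,v')$ a *large turn* if $|d_w(v,v')|\ge L/2$. Since $L>2$, there are finitely many by (B4).

Choose a chain $v=v_0,v_1,\dots,v_k=v'$ whose interior terms increase in $(v,v')$ and include all large turns. By Lemma 2.2(a), consecutive pairs are small. Define $\Phi_{v'v}$ by composition. Inserting another vertex of $(v,v')$ creates a small triple, so by Step 1 the result is independent of the chain. In particular,
$$\Phi_{vv'}=\Phi_{v'v}^{-1},\qquad \Phi_{v'v}=\Phi_{v'w}\Phi_{wv}\quad\text{for }w\in(v,v').$$

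This proves (5) if the three vertices have a centre, or if one separates the other two. Otherwise we induct on the number of large turns. If the leg of one vertex contains a large turn $w$, the last identity lets us replace that vertex by $w$, which lowers the number. If there are no large turns, the triple is small and Step 1 applies.

**Step 3: the action.** By (5) and equivariance,
$$\gamma*x=\Phi_{o,\gamma o}(\gamma x)$$
defines an order-preserving action of $G$ on $F_o$. It restricts to the natural action of $P$, so $\alpha$ acts trivially.

The set $E_o$ contains every point over $P\subset X$, so $F_o$ is nonempty. The function $H([x]_o)$ descends to $F_o$, and $P$ translates its values by $\tau\not\equiv0$. Hence the action is nontrivial. ∎

From now on, $M$ is the exterior of $K$, $G=\pi_1M$, $P=\langle\mu,\lambda\rangle$ and $\alpha=\mu^p\lambda^q$. Since $H^2(G;\mathbb Z)=0$, every orientation-preserving action of $G$ on a circle lifts to $\mathbb R$. We can multiply the lift by a homomorphism $G\to\langle\sigma\rangle$. Thus **we may choose $m=e(\mu)$ to be any integer**, without changing $e(\lambda)$.

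## 3. Hyperbolic fibred knots

Let $S$ be the fibre, of genus $g$, with a finite-area hyperbolic metric on its interior. The group $G=\pi_1S\rtimes\mathbb Z$ acts on $\partial\mathbb H^2$. It preserves the lifted stable geodesic lamination of the monodromy. The set of cusps is $V=G/P$, which gives (B1).

The complementary region containing the puncture is a punctured ideal polygon with $a\ge1$ sides. Its lift at a cusp $v$ has a bi-infinite sequence of sides, whose endpoints are not cusps. Define a branch at $v$ to be the set of cusps behind one side. Distinct cusps have disjoint lifted regions, which gives (T).

Orient the circle so that $\lambda$ moves $V\setminus\{o\}$ forward, and let $h$ number the branches at $o$ consecutively. Then (B3) holds with
$$t(\lambda)=a,\qquad t(\mu)=-b,$$
where $a\mu+b\lambda$ is the *degeneracy locus*.

To check (B4), fix an invariant family of disjoint horoballs at the cusps. If $|d_v(x,y)|\ge2$, the interval between $x$ and $y$ contains an entire branch at $v$. So their projections to the horocycle at $v$ are at distance at least some fixed $\eta>0$.

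Put $x=\infty$ and $y=0$ in the upper half-plane, and let $\delta_v$ be the Euclidean diameter of the horoball at $v$. That distance is then $\delta_v/|v|$. Disjointness of horoballs bounds $\delta_v$ above and gives $\delta_v\delta_0\le v^2$. So $\delta_v\ge\eta|v|$ bounds $|v|$ above and forces $\delta_v\ge\eta^2\delta_0$. Only finitely many disjoint horoballs satisfy these bounds.

Next, $e(\lambda)=-(2g-1)$. Its absolute value is $2g-1$, the relative Euler number of a finite-area hyperbolic structure. For the sign, a product $f$ of $g$ commutators of lifted circle homeomorphisms satisfies $\min(f(x)-x)<2g-1$ [EHN]. With our orientation, $\min(\lambda x-x)=e(\lambda)$.

Put $n=|qa-pb|$. If $n\ge2$, then $K(r)$ carries a pseudo-Anosov flow [Fr], so it is irreducible with infinite fundamental group. Theorem 2.1 now gives the following.

**Proposition 3.1.** *Suppose that $n\ge3$, and that for some integer $m$*
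$$\theta=\frac{2g-1-mr}{a-br}\in(0,1)\qquad\text{and}\qquad m-b\theta\ne0.$$
*Then $K(r)$ is LO.*

By a theorem of Gabai (see [KR, Theorem 4.5]), after mirroring we have either $b=0$, or $b=1$ and $a\ge2$. We choose $m$ as follows.

- **$b=0$ and $|r|<1$.** Choose $m$ with $2g-2<mr<2g-1$. Then $m\ne0$ and $\theta\in(0,1)$. We have $n\ge3$ unless $a=1$ and $r=\pm1/2$.
- **$b=1$ and $r<a/2$.** Since $a-r>|r|$, some $m$ satisfies $0<2g-1-mr<a-r$. We have $n\ge3$ unless $(a,r)=(3,1)$.
- **$b=1$, $a\ge2g$ and $r<2g-1$.** Take $m=1$. We have $n\ge3$ unless $a=2g$ and $r=2g-2$.

When $b=1$, the condition $m-b\theta\ne0$ is automatic.

In all three exceptional cases $n=2$. The group $\pi_1K(r)$ then acts faithfully on the ideal circle of the flow [Fe]. The Euler class of this action is that of the normal bundle of the flow [BGH2, Appendix]. It suffices to show that this class vanishes, since the action then lifts to $\mathbb R$.

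In the first two cases $K(r)$ is a homology sphere, so the class vanishes. In the third, we compute as in [Hu], using the section normal to $\partial M$. The Poincaré dual is $\chi(S)\mu+\kappa$, where $\kappa$ is the surgery core and both curves are oriented by the flow. In the filling torus, $2\kappa=a\mu+\lambda=2\mu$. So the class is $(2-2g)\mu=0$ in $\mathbb Z/(2g-2)$.

This proves Theorem B for hyperbolic knots, and parts (1) and (2) of Theorem C.

**Proof of the last assertion of Theorem C.** The knots in question are fibred and strongly quasipositive [Ru, Ni, He]. Their monodromies are therefore right-veering [He, HKM], so $b=1$. We must show that $a\ge2g$.

Suppose that $K(p)$ is a lens space with $p>0$. The slope is an integer by the cyclic surgery theorem, and $n=|a-p|\le1$. Greene's inequality $2g-1\le p-2\sqrt{(4p+1)/5}$ [Gr] gives $p\ge2g+1$. Hence $a\ge2g$.

Now suppose that $K$ has a positive diagram with $N$ crossings. The blackboard longitude $\lambda\mu^N$ is a product of $N$ conjugates of $\mu$, the meridians of the overpasses. These generate $G$. So two of the factors, in order, are meridians $\mu_v,\mu_w$ at distinct vertices $v,w$.

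Take $m=1$ and any irrational $\theta\in(0,1)$. The level sets of $H$ are then single blocks. So there is a unique admissible order, and it is $\sigma$-invariant. In the order $\lhd$ of Lemma 2.3, each $\gamma\in P$ has translation number $\tau(\gamma)$ relative to $\sigma$. Since $\tau(\mu)=1-\theta>0$, every conjugate of $\mu$ moves every point up. Hence $\lambda\mu^Nx\unrhd\mu_v\mu_wx$ for all $x$.

Let $x$ lie over $B=\pi_w(v)$. Then $\mu_wx$ does not lie over $B$, so by (T) it lies over $\pi_v(w)$. In the same way, $\mu_v\mu_wx$ lies over $B$ again. Since $x\lhd\mu_wx\lhd\mu_v\mu_wx$, equation (1) shows that $\rho_w(\mu_v\mu_wx)$ is a strictly later lift of $B$ than $\rho_w(x)$. Iterating shows that $\mu_v\mu_w$ has translation number at least $1$. Therefore
$$1\le\tau(\lambda\mu^N)=-(2g-1)+a\theta+N(1-\theta).$$
Letting $\theta\to1$ gives $a\ge2g$. ∎

## 4. Hyperbolic knots that are not fibred

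Let $S$ be a minimal genus Seifert surface. By [Ga, Theorem 3.1], $S$ is a leaf of a co-oriented taut finite-depth foliation $\mathcal F$ of $M$ that meets $\partial M$ transversely in circles. Its compact leaves are nonseparating and incompressible. So they have nonempty boundary and negative Euler characteristic.

### 4.1. Leaves and boundary planes

Identify $V$ with the set of boundary planes of $\tilde M$, and let $\lambda_v$ be the longitude stabilising $v$. Distinct planes have distinct longitudes, since $M$ is hyperbolic.

Let $\mathcal L$ be the leaf space of $\tilde M$, which is connected. Two leaves are *comparable* if they are equal or are joined by a transversal. For a leaf $\ell$, let $V_\ell$ be the set of planes that it meets. It meets each in a single line, since no transversal meets a leaf twice.

Each $V_\ell$ is infinite. For lifts of compact leaves this follows from $\chi<0$. Any other leaf of $\mathcal F$ accumulates on a compact leaf, so it has infinitely many boundary circles.

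The lifts of $S$ are the edges of the Bass–Serre tree, directed by the co-orientation. Those meeting $v$ form a directed line $A_k(v)$, $k\in\mathbb Z$.

**Lemma 4.1.**

(a) *If $v\notin V_\ell$, then $\ell$ is incomparable with some $A_k(v)$.*

(b) *If $v\ne w$, only finitely many $A_k(v)$ meet $w$. Moreover, $A_k(v)$ and $A_l(w)$ are incomparable for all large $k,l$.*

*Proof.* (a) For large $k$, the leaf $\ell$ is on the positive side of $A_{-k}(v)$ and on the negative side of $A_k(v)$. If it were comparable with both, it would separate them, and so it would meet $v$.

(b) Since $S$ is nonseparating and is not a fibre, $\pi_1S$ is geometrically finite by the theorem of Thurston and Bonahon [Bo]. Its convex core therefore maps properly to the hyperbolic knot complement. Hence the convex hulls in $\mathbb H^3$ associated to the lifts of $S$ form a locally finite family.

If a lift meets $v$ and $w$, its hull contains the geodesic joining the two corresponding parabolic points. So there are finitely many such lifts. The two directed lines thus have different forward ends. Edges far out towards these ends lie on no common directed path, so they are incomparable. ∎

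### 4.2. A circular order

Two subsets of a circularly ordered set are *unlinked* if they are disjoint and no two points of one separate two points of the other.

**Lemma 4.2.** *There is an orientation-preserving action of $G$ on a circle containing an equivariant family of disjoint arcs $J_v$, $v\in V$. The induced circular order on $V$ has these properties.*

(a) *On $V_\ell$ it is the cyclic order of the boundary lines of the planar surface $\ell$.*

(b) *Every $\lambda_v$-orbit in $V\setminus\{v\}$ is unbounded in both directions.*

(c) *If $\ell$ and $\ell'$ are incomparable, then $V_\ell$ and $V_{\ell'}$ are unlinked.*

*Proof.* Double $(M,\mathcal F)$ along its boundary. This gives a taut finite-depth foliation of a closed manifold $Y$. Its invariant transverse measures are supported on compact leaves, which have $\chi<0$. By Candel's theorem [Can], it has a leafwise hyperbolic metric.

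The universal circle theorem [CaD, Theorem 6.2] applies to taut foliations with hyperbolic leaves. It gives an action of $\pi_1Y$ on a circle $C$, and equivariant monotone maps $\phi_\ell:C\to\partial_\infty\ell$ for the leaves of $\tilde Y$. We use two properties of the construction (see also [Cal, §4]).

- For $u\in C$, the point $\phi_\ell(u)$ varies continuously with $\ell$.
- For incomparable $\ell,\ell'$, the core of $\phi_{\ell'}$ lies in the closure of one gap of $\phi_\ell$. In other words, there are points $\xi,\xi'$ with
$$C=\phi_\ell^{-1}(\xi)\cup\phi_{\ell'}^{-1}(\xi').\tag{7}$$

Regard $\tilde M$ as a subset of $\tilde Y$. The fold $Y\to M$ lifts to a retraction that takes leaves to leaves and transversals to transversals. So $\mathcal L$ embeds in the leaf space of $\tilde Y$, and incomparable leaves remain incomparable.

For $v\in V_\ell$, the line $\ell\cap v$ is a $\lambda_v$-invariant quasigeodesic, whose endpoints vary continuously with $\ell$. They cut $\partial_\infty\ell$ into two open arcs. Let $J_v\subset C$ be the preimage of the arc facing away from $\tilde M$, and let $J_v'$ be the preimage of the other.

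Both are components of $C\setminus\mathrm{Fix}(\lambda_v)$. By continuity they are locally constant in $\ell$, and hence independent of the leaf $\ell$ meeting $v$. We claim that
$$J_v\subset J'_w\qquad\text{for all }v\ne w.\tag{8}$$
This is clear if $v$ and $w$ meet a common leaf.

Fix $w$, and let $\ell$ be a leaf missing $w$. By Lemma 4.1(a), choose an incomparable leaf $\ell'$ meeting $w$, and put $I=\phi_{\ell'}^{-1}(\xi')$. By (7), we have $J_v\subset I$ for all $v\in V_\ell$ with at most one exception. For an exception, $J_v\supset C\setminus I$. Also, $I$ is either contained in $J'_w$ or disjoint from it.

So each leaf of $\mathcal L$ has exactly one of two types. Either all but at most one $v\in V_\ell$ satisfy $J_v\subset J_w'$, or all but at most one satisfy $J_v\cap J_w'=\emptyset$. Nearby leaves share at least three planes, so the type is locally constant. Leaves meeting $w$ have the first type, and hence all leaves do. In particular, $I\subset J_w'$ always.

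Thus for $v\ne w$, either (8) holds or $J_v\supset C\setminus J_w'\supsetneq J_w$. In the second case, exchanging $v$ and $w$ gives $J_w\subset J_v'$ or $J_w\supsetneq J_v$. Both are impossible, so (8) holds.

The arcs are therefore disjoint, and (a) follows from monotonicity of $\phi_\ell$. Part (b) holds because $\lambda_v$ has no fixed point in $J_v'$.

For (c), we showed that the arcs indexed by $V_{\ell'}$ miss $\phi_{\ell'}^{-1}(\xi')$. Likewise, those indexed by $V_\ell$ miss $\phi_\ell^{-1}(\xi)$. By (7), the two families lie in disjoint arcs of $C$. ∎

### 4.3. The branch system

**Proposition 4.3.** *The pair $(G,P)$ has a branch system with $t(\lambda)=1$.*

*Proof.* Lifting the arcs $J_v$ to $\mathbb R$ gives (B1). Orient the circle so that $\lambda_v$ moves $V\setminus\{v\}$ forward.

*(B2).* Put $R_k(v)=\bigcup_{l\ge k}V_{A_l(v)}$. By Lemma 4.1(b), these sets decrease to $\{v\}$. Declare $x$ and $y$ to be in the same branch at $v$ if the closed interval between them in $V\setminus\{v\}$ misses some $R_k(v)$. This defines a $G$-invariant family of partitions into intervals.

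If several sets share a point, and each is unlinked from a given set, then so is their union. Apply this twice, using Lemmas 4.1(b) and 4.2(c). We find that $R_k(v)$ and $R_k(w)$ are unlinked for $v\neq w$ and large $k$.

Suppose (T) fails for $v,w,x$. Take $k$ so large that these two sets are unlinked and miss $x$. Then there are $v'\in R_k(v)$ and $w'\in R_k(w)$ such that $x,v',w,v,w'$ occur in this cyclic order or its reverse. This contradicts unlinking.

*(B3).* The set $R_k(o)\setminus\{o\}$ is nonempty and $\lambda$-invariant. By Lemma 4.2(b), it meets every interval $[x,\lambda x]$. So $\lambda$ moves every branch at $o$ forward, with unbounded orbits. Fix a branch $B_0$ and define
$$t(\gamma)=\lim_{k\to\infty}\tfrac1k\max\{i:\lambda^iB_0\le\gamma^kB_0\},\qquad h(B)=\sup\{t(\gamma):\gamma\in P,\ \gamma B_0\le B\}.$$
The translation number $t$ is a homomorphism because $P$ is abelian, and $t(\lambda)=1$. The function $h$ is finite, nondecreasing and equivariant.

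*(B4).* By Lemma 2.2(b), for all but finitely many $v$, two of any three given points share a branch at $v$. For such $v$,
$$|d_v(x,z)|\le\max(|d_v(x,y)|,|d_v(y,z)|).$$
So the pairs satisfying (B4) form an equivalence relation. The connected space $\mathcal L$ is covered by the open sets $\{\ell:v\in V_\ell\}$. It therefore suffices to treat $x,y$ in a common $V_\ell$.

Suppose that $|d_v(x,y)|>1$. After possibly exchanging $x$ and $y$, we have
$$x<\lambda_vx<y<\lambda_vy\quad\text{in }V\setminus\{v\}.\tag{9}$$
Then $[x,y]$ meets every $V_{A_k(v)}$, so $V_\ell$ is unlinked from none of them. Lemmas 4.1(a) and 4.2(c) force $v\in V_\ell$.

Fix a compact arc $\beta\subset\ell$ joining the planes $x$ and $y$. The element $\lambda_v$ preserves $\ell$. By (9) and Lemma 4.2(a), the arcs $\beta$ and $\lambda_v\beta$ intersect. Proper discontinuity leaves only finitely many possibilities for $\lambda_v$, and hence for $v$. ∎

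### 4.4. Theorem A for these knots

Put $c=t(\mu)$. Whenever $\theta\in(0,1)$, we have $\tau(\lambda)=e(\lambda)+\theta\ne0$. So the last hypothesis of Theorem 2.1 is automatic.

We first show that $|c|\le2$. Otherwise take $\alpha=\mu$ and $m=-\operatorname{sign}(c)$, so that $\theta=1/|c|$. Theorem 2.1 would then give a nontrivial action of $\pi_1S^3$.

Now let $0<|p/q|<1/3$ with $p/q\ne\pm1/4$. Then
$$t(\alpha)=q+pc\ \ge\ q-2|p|\ >\ \max(2,|p|).$$
Choose $m$ so that $-e(\alpha)=-(pm+q\,e(\lambda))$ lies in $\{1,\dots,|p|\}$. Then $\theta\in(0,1)$, and Theorem 2.1 shows that $K(r)$ is LO. ∎

## 5. Completion of Theorems A and B

Sections 3 and 4 treat hyperbolic knots. For a torus knot and $0<|r|<1$, the manifold $K(r)$ is a Seifert fibred non-L-space, so it is LO by [BGW].

Let $K$ be a satellite. Choose an innermost companion $K_0$, which is a torus knot or is hyperbolic. If $K$ is fibred, then so is $K_0$ [HMS]. Let $w\ge0$ be the winding number of $K$ in the companion solid torus.

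If $w=0$, every rational surgery on $K$ other than a cabling slope is LO [BGH2]. Cabling slopes are integers, so this case is done.

Suppose that $w\ge1$. Write $K(r)=M_0\cup_TM_1$, where $M_0$ is the exterior of $K_0$. The first homology of the pattern exterior is free on $\mu$ and $\lambda_0$, with $\mu_0=w\mu$ and $\lambda=w\lambda_0$. So
$$f(\mu)=qw,\qquad f(\lambda_0)=-p$$
defines a homomorphism $f:\pi_1M_1\to\mathbb Z$. Its kernel on $\pi_1T$ is generated by the slope $r/w^2$.

The group $\Gamma=\pi_1K_0(r/w^2)$ is nontrivial and left-orderable, by the cases already proved. The image of $\pi_1T$ in $\Gamma$ is cyclic and normally generates $\Gamma$, so it is infinite cyclic. We obtain a homomorphism
$$\pi_1K(r)\longrightarrow\Gamma*_{\mathbb Z}\mathbb Z$$
whose image contains $\Gamma$. An amalgam of left-orderable groups over a cyclic subgroup is left-orderable [BG]. Hence $K(r)$ is LO. ∎
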